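\documentclass[10pt]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=cyan,linkcolor=teal]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Bif}{{\rm Bif}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title[Robust bifurcations of linear groups]{Robust bifurcations of linear groups and the boundary of the Anosov locus}
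\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider holomorphic families of representations in a complex simple Lie group that are generically Zariski dense and have at least two moduli. We prove that the bifurcation locus of such a family is the closure of its interior, and that the Anosov locus is the interior of its closure. As an application, a robustly quasi-isometric representation of a free or surface group in $\SL(3,\C)$ is Anosov as soon as it is a limit of Anosov representations.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{holomorphic family} of representations of a finitely generated group $\G$ in a complex Lie group $G$ is a collection of homomorphisms $\rho_t:\G\to G$, indexed by a connected complex manifold $M$, such that all the maps $t\mapsto\rho_t(\g)$ are holomorphic. For $G=\PSL(2,\C)$ the parameter space decomposes into two sets:
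\begin{enumerate}[(i)]
\item The open \emph{stability locus}, on which it does not depend locally on $t$ which elements are loxodromic.
\item The closed \emph{bifurcation locus}, near each point of which some loxodromic element turns elliptic.
\end{enumerate}

Suppose that the family is non-trivial, non-elementary and generically faithful. By Sullivan's structural stability theorem \cite{Sul85} (see also \cite{DD}) the stability locus is the interior of the set of discrete and faithful parameters. The latter set is closed. Hence the bifurcation locus is the closure of its interior: every bifurcation can be perturbed into a \emph{robust} one. This is a basic difference between Kleinian groups and rational maps, whose bifurcation loci are nowhere dense.

Both theories have been extended to higher dimension. For endomorphisms of $\C\P^k$, stability was defined by Berteloot--Bianchi--Dupont \cite{BBD}, and open sets of bifurcations were found near special maps by Dujardin \cite{Duj17}, Taflin \cite{Taf} and Biebler \cite{Bie}. Dujardin asked whether the bifurcation locus is the closure of its interior \cite[Question 2.10]{Duj22}. For linear groups, Martin-Baillon \cite{MB} introduced \emph{proximal stability} and related it to Lyapunov exponents, extending work of Deroin--Dujardin \cite{DD}. Applied to the fundamental representations of $G$, his definition gives a bifurcation locus $\Bif_\alpha\subset M$ for each simple root $\alpha$ (Definition \ref{d.stable}). For $G=\SL(d,\C)$ and the $k$-th root, it is the closure of the set of parameters at which the gap between the moduli of the $k$-th and $(k+1)$-st eigenvalues of some element closes up.

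This paper answers the counterpart of Dujardin's question for linear groups. Throughout, $G$ is a simply connected complex simple Lie group. We call a family \emph{admissible} if some $\rho_t$ has Zariski dense image and two of the functions $t\mapsto\tr\Ad\rho_t(\g)$ have linearly independent differentials at some point.

\begin{thmA}\label{A}
For every admissible holomorphic family of representations in $G$ and every simple root $\alpha$, the bifurcation locus $\Bif_\alpha$ is the closure of its interior.
\end{thmA}

\noindent Some hypothesis is needed: for the cyclic groups generated by ${\rm diag}(t,t^{-1})$ the bifurcation locus is the unit circle. Theorem \ref{t.local} gives a local statement that also covers families with one parameter. Sullivan's argument is not available in higher rank, because a family can bifurcate for one root while it stays Anosov, and so discrete, for another.

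Our proof produces a \emph{blender}, in the sense of Bonatti--D\'iaz \cite{BD}, near an arbitrary bifurcation. We first show in \S\ref{s.tang} that bifurcations are detected by incidences between attracting points and repelling hyperplanes. In \S\ref{s.neutral} we make such an incidence non-degenerate and obtain an element that acts as an irrational rotation on an attracting projective line; for $\SL(2,\R)$-cocycles a similar mechanism appears in Avila--Bochi--Yoccoz \cite{ABY}. After a small perturbation, the powers of this element approximate a continuous family of M\"obius transformations of the line, and in \S\ref{s.interior} we use them to build the blender. Creating blenders from a multiplier close to the unit circle is an idea of Dujardin \cite{Duj17} and Taflin \cite{Taf}, who did so near product maps. A statement of the same kind as Theorem \ref{A} for pairs of affine contractions of $\C$ is Bandt's conjecture, proved by Calegari--Koch--Walker \cite{CKW} with other methods.

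\medskip
The main examples of stable families consist of \emph{Anosov representations} of hyperbolic groups \cite{Lab,GW}. For a non-empty set $\theta$ of simple roots, the $\theta$-Anosov parameters form an open set $\mc A_\theta\subset M$. Our second result says that this set has no slits or punctures: if the Anosov property holds on a dense subset of an open set, then it holds on all of it.

\begin{thmA}\label{B}
For every admissible family of representations of a hyperbolic group in $G$, the Anosov locus $\mc A_\theta$ is the interior of its closure.
\end{thmA}

A representation is \emph{robustly quasi-isometric} if all nearby representations are quasi-isometric embeddings. With Sullivan's theorem in mind, Potrie \cite[Question 5]{Pot} asked whether such a representation, if not locally rigid, must be Anosov. Tsouvalas \cite{Tso} gave counterexamples for virtually free groups with torsion, and we refer to his paper for earlier ones. For free groups, Carvajales--Lessa--Potrie \cite{CLP} obtained a positive answer for reducible representations in $\SL(3,\R)$. Tsouvalas also constructed a robustly quasi-isometric \emph{semigroup} in $\GL(3,\C)$ that is a limit of Anosov semigroups without being Anosov \cite[Theorem 1.3]{Tso}. We show that groups behave differently.

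\begin{thmA}\label{C}
An admissible family of quasi-isometric embeddings of a hyperbolic group in $\SL(3,\C)$ has no bifurcations. If one of its members is Anosov, then so are all the others.
\end{thmA}

These results apply to the representation varieties of free and surface groups.

\begin{cor}\label{c.intro}
Let $\G$ be a non-abelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least two.
\begin{enumerate}
\item The set of $\theta$-Anosov representations in $\Hom(\G,\SL(d,\C))$ is the interior of its closure. So is each of its connected components, for instance the quasi-Hitchin ones.
\item If $\rho:\G\to\SL(3,\C)$ is robustly quasi-isometric, then $\rho(\g)$ has three eigenvalues of distinct moduli for every $\g\neq1$. If moreover $\rho$ is a limit of Anosov representations, then $\rho$ is Anosov.
\end{enumerate}
\end{cor}

Thus, for these groups and for $\SL(3,\C)$, Potrie's question has a positive answer on every component of the robustly quasi-isometric locus that contains an Anosov representation. We do not decide whether there are other components.

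\setcounter{tocdepth}{1}
\tableofcontents

\section{Proximal stability}

\subsection{Proximal elements}\label{s.prox}
For an endomorphism $A$ of a complex vector space, let $\lambda_1(A),\lambda_2(A),\dots$ be its eigenvalues in order of non-increasing modulus, and let $R(A)=|\lambda_1(A)|$ be its spectral radius. We call $A$ \emph{proximal} if $|\lambda_1(A)|>|\lambda_2(A)|$. This is an open condition, under which $\lambda_1(A)$ and its spectral projector $\Pi_A$ are holomorphic in $A$, and $\lambda_1(A)^{-n}A^n\to\Pi_A$ locally uniformly. The function $\log R$ is plurisubharmonic, being the decreasing limit of $2^{-k}\log\|A^{2^k}\|$.

Fix a maximal torus of $G$ and a set of simple roots. For a simple root $\alpha$, let $\tau_\alpha:G\to\SL(V_\alpha)$ be the irreducible representation whose highest weight is the fundamental weight $\omega_\alpha$. For $\SL(d,\C)$ these are the exterior powers of $\C^d$.

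\begin{dfn}[Eigenvalue gap]
For $g\in G$ we set
\[\ell_\alpha(g):=\log|\lambda_1(\tau_\alpha(g))|-\log|\lambda_2(\tau_\alpha(g))|.\]
The element $g$ is \emph{$\alpha$-proximal} if $\ell_\alpha(g)>0$, and \emph{loxodromic} if this holds for all simple roots.
\end{dfn}

The weights $\omega_\alpha$ and $\omega_\alpha-\alpha$ of $V_\alpha$ have multiplicity one, and every other weight is obtained from $\omega_\alpha-\alpha$ by subtracting simple roots. Hence $\ell_\alpha(g)$ is the value of $\alpha$ on the Jordan projection of $g$. A loxodromic element is regular semisimple, and its eigenvalues on $V_\alpha$ satisfy $|\lambda_1|>|\lambda_2|>|\lambda_i|$ for $i\ge3$. We will need the following property of its first two eigenvectors.

\begin{lem}\label{l.codim}
Let $v_1,v_2\in V_\alpha$ be eigenvectors for the two largest eigenvalues of a loxodromic element, and let $\psi\in V_\alpha^*$ be non-zero. Then
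\[Y:=\{q\in G\mid\psi(qv_1)=\psi(qv_2)=0\}\]
has codimension at least two in $G$.
\end{lem}

\begin{proof}
After a conjugation, $v_1$ and $v_2$ have weights $\omega_\alpha$ and $\omega_\alpha-\alpha$. The stabilizer $P$ of the line $\C v_1$ is a maximal parabolic subgroup. The root subgroup $U_{-\alpha}$ preserves the plane $\C v_1+\C v_2$, since $\omega_\alpha-2\alpha$ is not a weight. Both groups are connected, and together they generate $G$.

By irreducibility, $Y':=\{q\mid\psi(qv_1)=0\}$ is a proper subvariety of $G$. An irreducible hypersurface contained in $Y$ would thus be a component of both $Y$ and $Y'$. As $Y$ is right invariant under $U_{-\alpha}$ and $Y'$ is right invariant under $P$, this hypersurface would be right invariant under $G$, which is absurd.
\end{proof}

\subsection{Holomorphic families}
Let $(\rho_t)_{t\in M}$ be a holomorphic family of representations of $\G$ in $G$, and let $l=\dim_\C M$. Until the end of \S\ref{s.interior} we fix $\alpha$ and write $V=V_\alpha$. We use the same letter for $\g\in\G$ and for the holomorphic map $t\mapsto\tau_\alpha(\rho_t(\g))\in\SL(V)$. A \emph{ball} in $M$ is an open ball in a holomorphic chart.

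\begin{dfn}[Bifurcation locus, {\cite{MB}}]\label{d.stable}
The family is \emph{$\alpha$-stable} on a connected open set $U$ if every $\g\in\G$ that is proximal at one point of $U$ is proximal at all points of $U$. The \emph{bifurcation locus} $\Bif_\alpha$ is the complement of the union of all such open sets.
\end{dfn}

The family is then $\alpha$-stable on every connected open set disjoint from $\Bif_\alpha$.

\begin{lem}\label{l.max}
Let $U$ be a ball on which $\log R(\g)$ is pluriharmonic. If $\g$ is proximal at one point of $U$, then it is proximal on $U$.
\end{lem}

\begin{proof}
The function $-\ell_\alpha(\rho_t(\g))=\log R(\wedge^2\g)-2\log R(\g)$ is plurisubharmonic and non-positive on $U$, and it is negative somewhere. By the maximum principle it is negative everywhere.
\end{proof}

\begin{dfn}[Exceptional parameters]
We denote by $E\subset M$ the closed set of parameters $t$ such that $\Ad\circ\rho_t$ is reducible or has a real character.
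\end{dfn}

\begin{lem}\label{l.dense}
If $t\notin E$, then $\rho_t(\G)$ is Zariski dense in $G$ regarded as a real algebraic group, and it contains a loxodromic element.
\end{lem}

\begin{proof}
Let $\mathfrak h\subset\mathfrak g$ be the Lie algebra of the real Zariski closure of $\rho_t(\G)$. The complex subspaces $\mathfrak h\cap i\mathfrak h$ and $\mathfrak h+i\mathfrak h$ are invariant, so $\mathfrak h$ is zero, a real form of $\mathfrak g$, or all of $\mathfrak g$. In the first case $\rho_t(\G)$ is finite and preserves a compact real form. In both of the first two cases the adjoint character is therefore real. Hence $\mathfrak h=\mathfrak g$. Zariski dense subgroups of real semisimple groups contain loxodromic elements by Benoist--Labourie \cite{BL} and Prasad \cite{Pra}.
\end{proof}

We will use this as follows. If $t\notin E$, then finitely many non-zero polynomial functions on $G$, real or complex, are simultaneously non-zero at some element of $\rho_t(\G)$. Since $V$ is irreducible, $q\mapsto\psi(qv)$ is such a function whenever $\psi\in V^*$ and $v\in V$ are non-zero.

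\begin{lem}\label{l.generic}
If the family is admissible, then $E$ is nowhere dense in $M$ and $\Bif_\alpha\setminus E$ is dense in $\Bif_\alpha$.
\end{lem}

\begin{proof}
By Burnside's theorem, $\Ad\circ\rho_t$ is reducible exactly when its image does not span $\End(\mathfrak g)$. This defines a complex analytic subset of $M$, which is proper because some $\rho_t$ is Zariski dense. Outside another proper analytic subset, two adjoint traces define a submersion to $\C^2$, and there the preimage of $\R^2$ has real codimension two. So $E$ has zero $(2l-1)$-dimensional Hausdorff measure. A closed set with this property is nowhere dense, does not disconnect any ball, and is removable for locally bounded holomorphic functions \cite[Appendix]{Chi}.

Let $U$ be a ball with $\Bif_\alpha\cap U\subset E$, and let $\g$ be proximal somewhere in $U$. Then $\g$ is proximal on the connected set $U\setminus E$, and $\lambda_1(\g)$ extends holomorphically to $U$. By continuity the extension has modulus $R(\g)\ge1$. Lemma \ref{l.max} shows that $\g$ is proximal on $U$. Hence $U$ is disjoint from $\Bif_\alpha$.
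\end{proof}

\subsection{Tangencies}\label{s.tang}
Let $g\in\G$ be proximal on a ball $U$. Write $\Pi_g=v\otimes f$, where $v:U\to V$ and $f:U\to V^*$ are holomorphic and $f(v)=1$. For $s\in\G$, the function
\[T_s:=\tr(\Pi_gs)=f(sv)\]
vanishes exactly when $s$ sends the attracting point of $g$ into its repelling hyperplane.

\begin{dfn}[Tangency]
The pair $(g,s)$ has a \emph{tangency} at $t_0\in U$ if $T_s(t_0)=0$ and $T_s$ is not identically zero.
\end{dfn}

\begin{prop}\label{p.tang}
Let $g\in\G$ be proximal on a ball $U\subset M\setminus E$. The family is $\alpha$-stable on $U$ if and only if no pair $(g,s)$, with $s\in\G$, has a tangency in $U$.
\end{prop}

\begin{proof}
Suppose that the family is stable on $U$ and that $T_s\not\equiv0$. The matrices $\lambda_1(g)^{-n}g^ns$ converge locally uniformly to $\Pi_gs$, whose eigenvalues are $T_s,0,\dots,0$. For large $n$ the element $g^ns$ is thus proximal somewhere in $U$, hence everywhere. The holomorphic functions $\lambda_1(g)^{-n}\lambda_1(g^ns)$ have no zeros and converge locally uniformly to $T_s$. By Hurwitz's theorem $T_s$ has no zeros.

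Conversely, suppose that there are no tangencies, and let $\g$ be proximal at $t_*\in U$. Near $t_*$ write $\Pi_\g=v'\otimes f'$. By Lemma \ref{l.dense} there are $p_i,q_j\in\G$, for $1\le i,j\le\dim V$, such that at $t_*$ the covectors $fp_i$ form a basis of $V^*$, the vectors $q_jv$ form a basis of $V$, and $f(p_iv')f'(q_jv)\ne0$. Near $t_*$ we have
\[\lambda_1(\g)^{-n}\,T_{p_i\g^nq_j}\longrightarrow f(p_iv')f'(q_jv).\]
For large $n$ the function $T_{p_i\g^nq_j}$ is therefore not identically zero, and so it has no zeros in $U$. The functions
\[u_n^{ij}:=\tfrac1n\log|f(p_i\g^nq_jv)|\]
are then pluriharmonic on $U$ and locally uniformly bounded above, and near $t_*$ they converge to $\log R(\g)$. By Harnack's theorem and the identity principle, they converge on $U$ to a pluriharmonic function $u$ that does not depend on $i,j$.

On a dense open subset of $U$ the $fp_i$ and the $q_jv$ are still bases. There we get $\log R(\g)=\lim_n\frac1n\log\|\g^n\|=\lim_n\max_{i,j}u^{ij}_n=u$. By continuity $\log R(\g)=u$ on $U$, and Lemma \ref{l.max} applies.
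\end{proof}

\section{Neutral elements}\label{s.neutral}

When an element stops being proximal, many of its eigenvalues may reach the maximal modulus at once, possibly with Jordan blocks. In this section we show that, after changing the element and moving the parameter slightly, only the simplest case needs to be considered.

\begin{dfn}[Neutral element]
An element $\g\in\G$ is \emph{neutral} at $t_1\in M$ if, near $t_1$, it has two simple eigenvalues $a_1(t),a_2(t)$ that are strictly larger in modulus than all its other eigenvalues, and the ratio $\mu=a_2/a_1$ satisfies the following: $|\mu(t_1)|=1$, $\mu(t_1)$ is not a root of unity, and $d\mu(t_1)\ne0$.
\end{dfn}

\begin{prop}\label{p.neutral}
Every neighborhood of a point of $\Bif_\alpha\setminus E$ contains a parameter at which some element of $\G$ is neutral.
\end{prop}

Fix a point of $\Bif_\alpha\setminus E$ and an element $g\in\G$ that is loxodromic there. On an arbitrarily small ball $U\subset M\setminus E$ around this point, $g$ stays loxodromic and can be conjugated holomorphically into the maximal torus. We obtain a holomorphic basis $v_1,v_2,\dots$ of eigenvectors of $g$, with dual basis $f_1,f_2,\dots$ and eigenvalues $\nu_i$, where $|\nu_1|>|\nu_2|>|\nu_i|$ for $i\ge3$. For $s\in\G$ we write
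\[s_{ij}:=f_i(sv_j),\]
so that $T_s=s_{11}$. The main step is to improve a tangency.

\begin{lem}\label{l.improve}
Suppose that $(g,s)$ has a tangency at $t_0\in U$. Then some pair $(g,s')$ has a tangency at a point $t_0'\in U$ with $s'_{12}(t_0')\ne0$. If $s_{21}(t_0)\neq0$, we can also require that $s'_{21}(t'_0)\ne0$.
\end{lem}

\begin{proof}
Restrict the family to a holomorphic disk through $t_0$ on which $s_{11}\not\equiv0$, with a coordinate $t$ such that $t_0=0$. We have
\[f_1sg^m=\sum_is_{1i}\,\nu_i^m\,f_i.\]
Discard the indices with $s_{1i}\equiv0$, and for the others write $s_{1i}=b_it^{k_i}(1+O(t))$ with $b_i\ne0$. Then $k_1\ge1$, and some $k_i$ is zero because the covector $f_1s$ does not vanish at $0$. The continuous function
\[r\longmapsto\max_{i\ne1}\left|\frac{\nu_i(0)}{\nu_1(0)}\right|r^{k_i-k_1}\]
is smaller than $1$ at $r=1$ and tends to infinity as $r\to0$. Choose $r\in(0,1)$ at which it equals $1$, and let $I$ be the set of indices that realize the maximum. Note that $k_i<k_1$ for $i\in I$.

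Now substitute $t=r^mz$. Since $\nu_i(r^mz)^m/\nu_i(0)^m\to1$, along a subsequence we have
\begin{equation}\label{e.bubble}
\frac{(f_1sg^m)(r^mz)}{r^{mk_1}\nu_1(0)^m}\longrightarrow\Psi(z):=b_1z^{k_1}f_1(0)+\sum_{i\in I}b_i'z^{k_i}f_i(0)
\end{equation}
locally uniformly in $z\in\C$, where $|b_i'|=|b_i|$. The polynomial $\Psi$ has terms of at least two different degrees, and $\Psi(z)\neq0$ for $z\neq0$.

In this paragraph all vectors and group elements are evaluated at $t=0$. By Lemma \ref{l.codim}, the variety
\[\{(q,z)\in G\times\C^*\mid\Psi(z)(qv_1)=\Psi(z)(qv_2)=0\}\]
has dimension at most $\dim G-1$, so its projection to $G$ lies in a proper subvariety. By Lemma \ref{l.dense} we can choose $q\in\G$ outside this projection such that neither the highest nor the lowest coefficient of $\Psi$ vanishes on $qv_1$. In particular $q_{11}(0)\neq0$. The polynomial $\Psi(z)(qv_1)$ has at least two terms, so it has a root $z_0\ne0$. By the choice of $q$ we have $\Psi(z_0)(qv_2)\ne0$.

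Set $s'=sg^mq$, with $m$ large in our subsequence. By \eqref{e.bubble} and Hurwitz's theorem, $s'_{11}$ is not identically zero and vanishes at a point $t_0'=r^mz_m$ with $z_m\to z_0$. Again by \eqref{e.bubble}, $s'_{12}(t_0')\neq0$. Finally, $\nu_1^{-m}s'_{21}\to s_{21}q_{11}$ locally uniformly, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.neutral}]
By Proposition \ref{p.tang}, some pair $(g,s)$ has a tangency in $U$. The dual $V^*$ is again a fundamental representation. On it $g^{-1}$ has eigenvectors $f_i$ with eigenvalues $\nu_i$, and in this basis the matrix of $s^{-1}$ is the transpose of $(s_{ij})$. Applying Lemma \ref{l.improve} to $V^*$ and $g^{-1}$, we obtain a tangency at which $s_{21}\ne0$. Applying it then to $V$ and $g$, we obtain $s\in\G$ and $t_0\in U$ such that
\[s_{11}\not\equiv0,\qquad s_{11}(t_0)=0,\qquad s_{12}(t_0)s_{21}(t_0)\neq0.\]
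In particular $s_{11}s_{22}-s_{12}s_{21}$ does not vanish on the closure of a small ball $U'$ around $t_0$.

Let $\g_n=g^ns$. The matrices $(\nu_1\nu_2)^{-n}\wedge^2\g_n$ converge uniformly on $U'$ to a matrix of rank one with trace $s_{11}s_{22}-s_{12}s_{21}$. For large $n$, therefore, $|\lambda_2(\g_n)|>|\lambda_i(\g_n)|$ on $U'$ for all $i\geq 3$, and the function
\[\sigma_n:=\lambda_1(\g_n)+\lambda_2(\g_n)\]
is holomorphic on $U'$. As $\nu_1^{-n}\g_n\to\Pi_gs$, we have $\nu_1^{-n}\sigma_n\to s_{11}$ uniformly. By Hurwitz's theorem, for large $n$ the function $\sigma_n$ has a zero in $U'$ and does not vanish identically.

At such a zero the two largest eigenvalues of $\g_n$ are opposite, hence simple. Nearby they are holomorphic functions $a_1,a_2$, and $\mu=a_2/a_1$ is non-constant and takes the value $-1$. On a small disk through this point on which $\mu$ is non-constant, the map $\mu$ is open and has isolated critical points. So the disk contains a non-critical point at which $\mu$ has modulus one and infinite order.
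\end{proof}

\section{Interior of the bifurcation locus}\label{s.interior}

This section is devoted to the following local statement. Together with Lemma \ref{l.generic} it proves Theorem \ref{A}.

\begin{thm}\label{t.local}
For every holomorphic family of representations in $G$, every point of $\Bif_\alpha\setminus E$ is a limit of interior points of $\Bif_\alpha$.
\end{thm}

By Proposition \ref{p.neutral}, it is enough to find interior points of $\Bif_\alpha$ arbitrarily close to a parameter $t_1\notin E$ at which an element $\g$ is neutral. Fix such $t_1$ and $\g$. Fix also $g\in\G$ that is proximal near $t_1$, and write $\Pi_g=v\otimes f$. In \S\ref{ss.choice} and \S\ref{ss.blender} everything is evaluated at $t_1$.

\subsection{The neutral line}\label{ss.choice}
Let $e_1\otimes e_1^*$ and $e_2\otimes e_2^*$ be the spectral projectors of $\g$ for $a_1$ and $a_2$. We set
\[D(z):=e_1\otimes e_1^*+z\,e_2\otimes e_2^*\quad(z\in\C),\qquad y(x):=\frac{e_2^*(x)}{e_1^*(x)}.\]
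Thus $y$ is the projection of $\P(V)$ to the line through $[e_1]$ and $[e_2]$, and $D(z)$ acts on this line as multiplication by $z$.

\begin{lem}\label{l.choice}
After possibly exchanging the indices $1$ and $2$, there are $p,q,s\in\G$ such that:
\begin{enumerate}
\item $f(pe_1)$, $f(pe_2)$, $e_1^*(qv)$ and $e_1^*(se_1)$ are non-zero.
\item $|y(se_1)|>|c|$, where $c:=-f(pe_1)/f(pe_2)$.
\item The $2\times2$ matrix $(e_i^*(se_j))$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
We use Lemma \ref{l.dense} three times. First choose $p$ with $f(pe_1)f(pe_2)\ne0$. As $V$ is irreducible, the rational function $h\mapsto y(hv)$ on $G$ is not constant, so its modulus is not constant either. Hence
\[h\longmapsto|e_2^*(hv)|^2-|c|^2|e_1^*(hv)|^2\]
is a non-zero real polynomial on $G$, and we can choose $q\in\G$ with $y(qv)\in\C^*$ and $|y(qv)|\neq|c|$. Exchanging the indices replaces $y$, $c$ and $\mu$ by their inverses. We can therefore assume that $|y(qv)|>|c|$.

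For $h\in G$ let $\delta(h)=\det(e_i^*(he_j))$, so that $\delta(1)=1$. Choose $s'\in\G$ with $f(s'e_1)\ne0$ and $\delta(qs')\ne0$. The sequence $\delta(qg^ms')$ is a matrix coefficient of the powers of the invertible matrix $\wedge^2g$. It is non-zero for $m=0$, hence, by the Cayley--Hamilton theorem, for infinitely many $m>0$. Moreover $[qg^ms'e_1]\to[qv]$. We take $s=qg^ms'$ for a suitable large $m$.
\end{proof}

\subsection{Construction of the blender}\label{ss.blender}
We now select finitely many of the matrices $sD(z)$. They will contract a ball of $\P(V)$ and have a covering property on hyperplanes.

\subsubsection{Contraction}
We identify the complement of $\P(\ker e_1^*)$ in $\P(V)$ with the affine space $\{e_1^*=1\}$. By Lemma \ref{l.choice}(2), there is a closed ball $B$ in this space, centered at $[se_1]$, such that
\begin{equation}\label{e.ball}
|c|<|y(x)|\qquad\text{and}\qquad\left|\frac{c}{y(x)}\right|^{1/4}|y(x')|<|y(x)|\qquad\text{for all }x,x'\in B.
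\end{equation}
Let $B'$ be a closed ball in the same space centered at $[qv]$. The matrix $sD(0)=se_1\otimes e_1^*$ sends the whole affine space to the center of $B$. It therefore has an open neighborhood $\mc N\subset\End(V)$ with the following property.
\begin{enumerate}
\item[(P1)] The projective map induced by any $A\in\mc N$ is defined on $B\cup B'$, sends $B\cup B'$ into the interior of $B$, and is $\frac12$-Lipschitz on $B$.
\end{enumerate}
Choose a punctured disk $Z=\{0<|z|<r_0\}$, with $r_0<1$, such that $sD(z|z|^\eta)\in\mc N$ for all $z\in Z$ and all $\eta\in\C$ with $|\eta|\le\frac12$.

\subsubsection{Covering}
Pick $z_*\in Z$. By (P1), $sD(z_*)$ has a fixed point $x_*$ in the interior of $B$. Set
\[y_*:=y(x_*)\ne0,\qquad\varphi_*:=e_2^*-y_*e_1^*.\]
The covector $\varphi_*$ vanishes on $x_*$, which is proportional to $s(e_1+z_*y_*e_2)$. Hence
\[\varphi_*(se_1)+z_*y_*\varphi_*(se_2)=0.\]
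By Lemma \ref{l.choice}(3), the numbers $\varphi_*(se_1)$ and $\varphi_*(se_2)$ are not both zero, so neither of them is. For $[\varphi]\in\P(V^*)$ close to $[\varphi_*]$ we can thus define
\[z(\varphi):=-\frac{\varphi(se_1)}{y_*\,\varphi(se_2)}.\]
This function is continuous, $z(\varphi_*)=z_*$, and $\varphi\, sD(z(\varphi))$ is a non-zero multiple of $\varphi_*$.

Let $\mc H\subset\P(V^*)$ be a compact neighborhood of $[\varphi_*]$ such that, for all $[\varphi]\in\mc H$, we have $z(\varphi)\in Z$ and the hyperplane $\ker\varphi$ meets $B$. Each $[\varphi]\in\mc H$ has a compact neighborhood that is sent into the interior of $\mc H$ by right multiplication with $sD(z(\varphi))$. Finitely many of these neighborhoods cover $\mc H$. We obtain a finite set $Z_0\subset Z$ and $\epsilon>0$ with the following property.
\begin{enumerate}
\item[(P2)] Suppose that $\|A_z-sD(z)\|<\epsilon$ for each $z\in Z_0$. Then for every $[\varphi]\in\mc H$ there is $z\in Z_0$ such that $\varphi A_z\ne0$ and $[\varphi A_z]\in\mc H$.
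\end{enumerate}
Finally set $z_0:=c/y_*$. Then $0<|z_0|<1$ by \eqref{e.ball}, and
\begin{equation}\label{e.entry}
f\,pD(z_0)=z_0f(pe_2)\,\varphi_*.
\end{equation}

\subsection{Proof of Theorem \ref{t.local}}
It remains to realize the blender inside the group, and to check that the incidences it produces do not persist.

\subsubsection{Rescaling the parameter}
As $d\mu(t_1)\neq0$, there are holomorphic coordinates $(w_1,\dots,w_l)$ centered at $t_1$ in which $\mu=\mu(t_1)e^{w_1}$. Let $\D=\{\eta\in\C^l\mid|\eta_i|<\frac12\text{ for all }i\}$. For large $N$ define an open embedding $\iota_N:\D\to M\setminus E$ by
\[\iota_N(\eta):=\tfrac1N\,(-1-\eta_1,\ \eta_2,\dots,\eta_l).\]
The images of these maps shrink to $t_1$.

Let $0<|z|<1$. The powers of $\mu(t_1)$ visit every arc of the unit circle with bounded gaps. Hence there are positive integers $n(z)=n(z,N)$ such that, as $N\to\infty$,
\[\frac{n(z)}N\to-\log|z|,\qquad\mu(t_1)^{n(z)}\to\frac z{|z|}.\]
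It follows that $\mu^{n(z)}\circ\iota_N\to z|z|^{\eta_1}$ uniformly on $\D$. The remaining eigenvalues of $\g$ are strictly smaller than $a_1$ in modulus at $t_1$, and so $(a_1^{-1}\g)^{n(z)}\circ\iota_N\to D(z|z|^{\eta_1})$. We get holomorphic maps on $\D$ with the uniform limits
\begin{align*}
A_z&:=\big(s\,(a_1^{-1}\g)^{n(z)}\big)\circ\iota_N\longrightarrow sD(z|z|^{\eta_1})\qquad(z\in Z_0),\\
\varphi_0&:=\big(f\,p\,(a_1^{-1}\g)^{n(z_0)}\big)\circ\iota_N\longrightarrow f\,pD(z_0|z_0|^{\eta_1}),
\end{align*}
where $s$, $p$ and $f$ on the right are evaluated at $t_1$. At $\hat\eta=(\frac14,0,\dots,0)$, the value of the second limit on a point $x\in B$ is
\[c\,f(pe_2)\left(|z_0|^{1/4}\frac{y(x)}{y_*}-1\right),\]
which is non-zero by \eqref{e.ball}. At $\eta_1=0$ the second limit is given by \eqref{e.entry}. Consequently there is an open neighborhood $\D'\subset\D$ of $0$ such that, for all large $N$:
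\begin{enumerate}[(a)]
\item For all $\eta\in\D$ and $z\in Z_0$ we have $A_z(\eta)\in\mc N$, and $[qv]\in B'$ at $\iota_N(\eta)$.
\item For all $\eta\in\D'$ and $z\in Z_0$ we have $\|A_z(\eta)-sD(z)\|<\epsilon$, and $[\varphi_0(\eta)]\in\mc H$.
\item The covector $\varphi_0(\hat\eta)$ does not vanish at any point of $B$.
\end{enumerate}
We fix such an $N$. The theorem follows once we show that $\iota_N(\D')\subset\Bif_\alpha$.

\subsubsection{Density of tangencies}
Let $\eta^0\in\D'$. By (b) and (P2), we can choose inductively $z_1,z_2,\ldots\in Z_0$ such that
\begin{equation}\label{e.stay}
[\varphi_0A_{z_1}\cdots A_{z_j}]\in\mc H\quad\text{at }\eta^0,\text{ for all }j\geq 0.
\end{equation}
We keep this sequence fixed and let $\eta$ vary in all of $\D$. By (a) and (P1), the formula
\[x_j:=[A_{z_1}\cdots A_{z_j}\,(qv)\circ\iota_N]\]
defines holomorphic maps $x_j:\D\to B$. They converge uniformly to a holomorphic map $x:\D\to B$, and $x(\eta)$ is the only point in the intersection of the nested sets $A_{z_1}(\eta)\cdots A_{z_j}(\eta)B$.

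Consider the holomorphic functions $F_j=\varphi_0(x_j)$ and their limit $F=\varphi_0(x)$. Every hyperplane in $\mc H$ meets $B$. So, by \eqref{e.stay}, the kernel of $\varphi_0(\eta^0)$ meets each of the sets $A_{z_1}(\eta^0)\cdots A_{z_j}(\eta^0)B$. Thus $F(\eta^0)=0$. On the other hand $F(\hat\eta)\neq0$ by (c). By Hurwitz's theorem, for large $j$ the function $F_j$ is not identically zero and has a zero as close to $\eta^0$ as we wish.

Up to a nowhere vanishing holomorphic factor, $F_j$ equals $T_{s_j}\circ\iota_N$, where
\[s_j:=p\,\g^{n(z_0)}\,s\g^{n(z_1)}\cdots s\g^{n(z_j)}\,q\in\G.\]
Hence every ball around $\iota_N(\eta^0)$ contains a tangency of some pair $(g,s_j)$. By Proposition \ref{p.tang}, $\iota_N(\eta^0)\in\Bif_\alpha$.\qed

\section{Anosov representations and quasi-isometric embeddings}

In this last section $\G$ is a hyperbolic group with word length $|\cdot|$. We write $|\g|_\infty=\lim_n|\g^n|/n$ for the stable length, which is positive exactly when $\g$ has infinite order.

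\subsection{The Anosov locus}
We take as a definition the characterization of Kapovich--Leeb--Porti \cite{KLP} and Bochi--Potrie--Sambarino \cite{BPS}.

\begin{dfn}[Anosov representation]
A representation $\rho:\G\to G$ is \emph{$\alpha$-Anosov} if the ratio of the first two singular values of $\tau_\alpha(\rho(\g))$ is at least $Ce^{\kappa|\g|}$, for some $C,\kappa>0$ and all $\g\in\G$. It is \emph{$\theta$-Anosov} if it is $\alpha$-Anosov for all $\alpha\in\theta$.
\end{dfn}

This condition is open \cite{Lab,GW}. It can be read off the eigenvalues, by the following theorem of Kassel--Potrie, applied to $V_\alpha$ regarded as a real vector space.

\begin{thm}[{\cite[Corollary 4.6]{KP}}]\label{t.KP}
A representation $\rho$ of a hyperbolic group is $\alpha$-Anosov if and only if there is $\kappa>0$ such that $\ell_\alpha(\rho(\g))\ge\kappa|\g|_\infty$ for all $\g\in\G$.
\end{thm}

The next lemma uses Harnack's inequality for multipliers, a familiar device in holomorphic dynamics (see for instance \cite{BeD}).

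\begin{lem}\label{l.harnack}
The set $\mc A_\alpha$ of $\alpha$-Anosov parameters is a union of connected components of $M\setminus\Bif_\alpha$.
\end{lem}

\begin{proof}
On the open set $\mc A_\alpha$ the $\alpha$-proximal elements are exactly those of infinite order, so $\mc A_\alpha$ is disjoint from $\Bif_\alpha$. Let $U$ be a component of $M\setminus\Bif_\alpha$ containing a point $t_0\in\mc A_\alpha$. For every $\g$ of infinite order, both $\tau_\alpha(\rho_t(\g))$ and the element $\rho_t(\g)$ keep their proximality on $U$. In particular $\log R(\tau_\alpha\rho_t(\g))$ is positive and pluriharmonic on $U$, and
\[u_\g(t):=\ell_\alpha(\rho_t(\g))=2\log R(\tau_\alpha\rho_t(\g))-\log R(\wedge^2\tau_\alpha\rho_t(\g))\]
is positive, continuous and plurisuperharmonic.

We claim that $\mc A_\alpha\cap U$ is closed in $U$. Let $t\in U$ be in its closure, and let $U'\Subset U$ be a ball centered at $t$. By Theorem \ref{t.KP}, the non-empty open set $\mc A_\alpha\cap U'$ is the union of the relatively closed sets
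\[K_j:=\{t'\in U'\mid u_\g(t')\ge|\g|_\infty/j\text{ for all }\g\in\G\},\qquad j\ge1.\]
One of them has positive Lebesgue measure. The mean value inequality for the positive superharmonic function $u_\g$, which is the weak form of Harnack's inequality, gives
\[u_\g(t)\ge\frac1{{\rm vol}(U')}\int_{U'}u_\g\ge\frac{{\rm vol}(K_j)}{j\,{\rm vol}(U')}\,|\g|_\infty.\]
By Theorem \ref{t.KP}, $t\in\mc A_\alpha$. Since $U$ is connected, $U\subset\mc A_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $U$ be a ball contained in the closure of $\mc A_\theta$, and let $\alpha\in\theta$. Then $\mc A_\alpha$ is dense in $U$, so $\Bif_\alpha$ has no interior points in $U$. By Theorem \ref{A}, $U$ is disjoint from $\Bif_\alpha$. By Lemma \ref{l.harnack}, $U\subset\mc A_\alpha$.
\end{proof}

\subsection{Quasi-isometric embeddings}
A representation $\rho:\G\to G$ is a quasi-isometric embedding if $\sum_\beta\log\|\tau_\beta(\rho(\g))\|$, summed over the simple roots, is bounded below by an increasing affine function of $|\g|$. The following proposition adapts the semicontinuity argument of Ma\~n\'e and Bochi \cite{Boc}, with tangencies providing the cancellation.

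\begin{prop}\label{p.qi}
Let $W\subset M\setminus E$ be a non-empty open set contained in $\Bif_\alpha$ for every simple root $\alpha$. Then $\rho_t$ is not a quasi-isometric embedding for $t$ in a dense subset of $W$.
\end{prop}

\begin{proof}
Set $L(h)=\sum_\beta\log R(\tau_\beta(h))$ for $h\in G$. This is a linear combination of the gaps $\ell_\alpha(h)$ with positive coefficients, so there is $\kappa>0$ with $\max_\alpha\ell_\alpha\ge\kappa L$. The function
\[J(t):=\inf_{|\g|_\infty>0}\frac{L(\rho_t(\g))}{|\g|_\infty}\]
is non-negative and upper semicontinuous, and it is positive if $\rho_t$ is a quasi-isometric embedding. Its points of continuity are dense, so it is enough to show that it vanishes at each of them in $W$.

Suppose that $J$ is continuous at $t_0\in W$ and that $J_0:=J(t_0)>0$. Let $0<\epsilon<\kappa/8$. Choose $g\in\G$ of infinite order that nearly realizes the infimum at $t_0$, and a root $\alpha$ that maximizes $\ell_\alpha(\rho_{t_0}(g))$. On a small ball $U\subset W$ around $t_0$ we then have
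\begin{equation}\label{e.J}
J(t)>(1-\epsilon)J_0,\qquad\frac{L(\rho_t(g))}{|g|_\infty}<(1+\epsilon)J_0,\qquad\frac{\ell_\alpha(\rho_t(g))}{|g|_\infty}>\frac\kappa2J_0.
\end{equation}
In particular $g$ is $\alpha$-proximal on $U$. By Proposition \ref{p.tang}, some pair $(g,s)$ has a tangency in $V_\alpha$ at a point $t\in U$. At this parameter $\Pi_gs\Pi_g=0$. Decomposing $g^n=\lambda_1(g)^n\Pi_g+g^n(1-\Pi_g)$, we find that the norm of $g^nsg^n$ on $V_\alpha$ is at most $|\lambda_1(g)\lambda_2(g)|^ne^{o(n)}$. With the trivial bound in the other fundamental representations, this gives
\begin{equation}\label{e.drop}
L(\rho_t(g^nsg^n))\le2nL(\rho_t(g))-n\ell_\alpha(\rho_t(g))+o(n).
\end{equation}

Next we check that there is no such cancellation in $\G$. Let $g^\pm\in\partial\G$ be the fixed points of $g$, and suppose that $sg^+=g^-$. Then $sgs^{-1}$ and $g^{-1}$ have the same attracting point and the same stable length, so $sg^ks^{-1}=g^{-k}$ for some $k\ge1$. At every parameter of $U$, the element $s$ then sends the top eigenvector of $g$ to an eigenvector of $g^k$ with eigenvalue $\lambda_1(g)^{-k}\neq\lambda_1(g)^k$. This forces $T_s\equiv0$, contrary to the definition of a tangency. So $sg^+\ne g^-$, and the Gromov products of $g^{2n}s$ and its inverse are bounded. By hyperbolicity,
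\[|g^nsg^n|_\infty=|g^{2n}s|_\infty\ge|g^{2n}|-O(1)\ge2n|g|_\infty-O(1).\]
Together with \eqref{e.drop} and the last two inequalities of \eqref{e.J}, this yields $J(t)\le(1+\epsilon-\kappa/4)J_0<(1-\epsilon)J_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The two simple roots of $\SL(3,\C)$ satisfy $\ell_{\alpha_1}(h)=\ell_{\alpha_2}(h^{-1})$. As $\G$ is a group, they have the same bifurcation locus and the same Anosov locus. If the bifurcation locus were non-empty, then by Theorem \ref{A} and Lemma \ref{l.generic} it would contain a non-empty open set disjoint from $E$. By Proposition \ref{p.qi}, some $\rho_t$ would not be a quasi-isometric embedding. So there are no bifurcations, and the second assertion follows from Lemma \ref{l.harnack}.
\end{proof}

\subsection{Free and surface groups}
We finish by applying these theorems to representation varieties, which can be singular.

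\begin{proof}[Proof of Corollary \ref{c.intro}]
The variety $X=\Hom(\G,\SL(d,\C))$ is irreducible. This is clear for free groups, and for surface groups it is a theorem of Rapinchuk--Benyash-Krivetz--Chernousov \cite{RBC}. A resolution of singularities $\pi:M\to X$ is thus a holomorphic family over a connected manifold. The map $\pi$ is surjective, and it is an open embedding on a dense open subset of $M$.

The group $\G$ surjects onto the free group of rank two. Among the representations that factor through this quotient there are Zariski dense ones, and on them the adjoint traces of the two free generators are algebraically independent. So two adjoint traces define a dominant map $M\to\C^2$, and the family is admissible.

(1) Let $O\subset X$ be an open set in which the $\theta$-Anosov representations are dense. Then $\mc A_\theta$ is dense in $\pi^{-1}(O)$. By Theorem \ref{B}, $\pi^{-1}(O)\subset\mc A_\theta$, so $O$ consists of $\theta$-Anosov representations. The statement on components follows because $X$ is locally connected.

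(2) Let $\rho=\pi(t)$ be robustly quasi-isometric. A ball $U$ around $t$ consists of quasi-isometric embeddings. It is an admissible family, by Lemmas \ref{l.dense} and \ref{l.generic} and the identity principle. By Theorem \ref{C} it has no bifurcations.

Let $\g\ne1$. The group $\G$ is residually free \cite{Bau}, and non-trivial word maps on $\SL(3,\C)$ are dominant \cite{Bor}. Hence the map $t'\mapsto\rho_{t'}(\g)$ is dominant, and the image of $U$ has non-empty interior. So $\g$ is loxodromic somewhere in $U$, and by stability it is loxodromic at $t$.

Finally, suppose that $\rho$ is a limit of Anosov representations. As $\pi$ is proper and surjective, we can choose $t\in\pi^{-1}(\rho)$ to be a limit of Anosov parameters. Then $U$ contains an Anosov parameter, and $\rho$ is Anosov by Theorem \ref{C}.
\end{proof}

\end{document}
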